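\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{definition}[theorem]{\sc Definition}
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{proposition}[theorem]{\sc Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\sc Remark}
\newtheorem{example}[theorem]{\sc Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HL}{\underline H}
\newcommand{\HU}{\overline H}
\newcommand{\cH}{\mathcal{H}_\gamma}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\conv}{conv}

\begin{document}

\title[Saddles and stochastic homogenization]{Saddles are the only obstruction to stochastic homogenization of Hamilton-Jacobi equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
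\subjclass[2020]{35B27, 60K37, 93E20.}
\keywords{Hamilton-Jacobi, nonconvex homogenization, random potential, stochastic optimal control, convex integration.}

\begin{abstract}
We consider a Hamilton-Jacobi equation on $\R^d$, with or without viscosity, whose Hamiltonian is superlinear, stationary and ergodic but need not be convex. The solution with linear initial data has a lower and an upper growth rate. These are deterministic functions of the slope, and the equation homogenizes if and only if they coincide. We determine exactly which pairs of functions arise in this way. They are the pairs that have the geometry of a saddle wherever they differ, and each of them is realized by a mixing medium.

We then study Brownian motion with controlled drift in a random potential, for which the existence of an effective Hamiltonian was known on the line. At large slopes the critical dimension is two. In the plane, the normalized logarithm of the optimal cost converges for every stationary ergodic potential. This is a case of a homogenization theorem for planar star-shaped Hamiltonians that needs no mixing. In dimension three and higher, convergence fails for a suitable potential of any prescribed amplitude, even under the hill and valley condition of the one-dimensional theory.
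\end{abstract}

\maketitle

\section{Introduction}

\subsection{Hamilton-Jacobi equations and controlled diffusions in random media}

Let $(T_x)_{x\in\R^d}$ be an ergodic measure-preserving action on a probability space $(\Omega,\mathcal F,\PP)$. We study the Hamilton-Jacobi (HJ) equation
\begin{equation}\label{HJ}
\partial_tu=F[u],\qquad F[u]=\tr\big(A(x,\omega)D^2u\big)+H(Du,x,\omega),
\end{equation}
with stationary coefficients. The matrix $A\ge0$ may be degenerate or zero. Let $u_\theta(t,x,\omega)$ be the viscosity solution with initial data $\theta\cdot x$, and set
\begin{equation}\label{rates}
\ell_t(\theta,\omega)=\frac{u_\theta(t,0,\omega)}t,\qquad
\HL(\theta)=\liminf_{t\to\infty}\ell_t(\theta,\omega),\qquad
\HU(\theta)=\limsup_{t\to\infty}\ell_t(\theta,\omega).
\end{equation}
The last two quantities are almost surely constant. We call them the lower and upper effective Hamiltonians. Equation \eqref{HJ} homogenizes, in the usual sense of almost sure locally uniform convergence under hyperbolic scaling, if and only if $\HL=\HU$.

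Our motivating example is a control problem. Let $V$ be a stationary ergodic Lipschitz potential with values in $[0,1]$, and let $c,\beta>0$. A controller adds an adapted drift $\alpha$ with $|\alpha|\le c$ to a Brownian motion, which produces a path $X$. The function
\[
u_\theta(t,x,\omega)=\inf_\alpha\log E_x\Big[e^{\beta\int_0^tV(X_s,\omega)\,ds+\theta\cdot X_t}\Big]
\]
solves \eqref{HJ} with
\begin{equation}\label{model}
A=\tfrac12I,\qquad H(p,x,\omega)=\tfrac12|p|^2-c|p|+\beta V(x,\omega).
\end{equation}
Yilmaz and Zeitouni \cite{YZ} introduced the lattice version of this problem and proved homogenization for $d=1$. Kosygina, Yilmaz and Zeitouni \cite{KYZ} did the same for \eqref{model}.

\subsection{Overview of the results}

Ziliotto \cite{Zil} showed that nonconvex HJ equations need not homogenize when $d\ge2$. Feldman and Souganidis \cite{FS} traced his example to a saddle point of the Hamiltonian. This leaves a basic question: what exactly do stationarity and ergodicity imply when there is no convexity?

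Theorem \ref{thm:main} answers this at the level of the growth rates \eqref{rates}. It gives a geometric condition that is necessary and sufficient for a pair of functions to be $(\HL,\HU)$ for some medium. Theorem \ref{thm:plane} deduces homogenization for a large nonconvex class in the plane. Theorem \ref{thm:control} treats \eqref{model} in all dimensions $d\ge2$.

\subsection{Assumptions on the medium}

We write $B(x,R)$ for the open ball, $B_R=B(0,R)$, and $|\cdot|$ for both Euclidean norm and Lebesgue measure. Fix $\gamma>1$. A \emph{medium} is a pair $(A,H)$, where $A=\Sigma\Sigma^T$, the fields $\Sigma$ and $H$ are stationary, and for some constant $C_0$,
\begin{equation}\label{ass}
\begin{gathered}
|\Sigma(x)|\le C_0,\qquad|\Sigma(x)-\Sigma(y)|\le C_0|x-y|,\qquad C_0^{-1}|p|^\gamma-C_0\le H(p,x)\le C_0(1+|p|^\gamma),\\
|H(p,x)-H(q,y)|\le C_0(1+|p|+|q|)^{\gamma-1}|p-q|+C_0(1+|p|^\gamma)|x-y|.
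\end{gathered}
\end{equation}
We denote by $\cH$ the set of functions of $p$ alone that satisfy these bounds for some $C_0$. When a medium is given, we may take $\Omega$ to be the compact metrizable space of all $(\Sigma,H)$ that satisfy \eqref{ass}, with the translation action.

A potential $V$ with values in $[0,1]$ \emph{has hills}, respectively \emph{has valleys}, if
\begin{equation}\label{hv}
\PP(V\ge h\text{ on }B_R)>0,\quad\text{respectively}\quad\PP(V\le h\text{ on }B_R)>0,
\end{equation}
for all $h\in(0,1)$ and $R>0$. The papers \cite{YZ,KYZ} assume both.

\subsection{Standard facts}\label{sec:facts}

Differential inequalities are meant in the viscosity sense. We use the following results, none of which needs convexity.
\begin{itemize}
\item[(i)] The Cauchy problem for \eqref{HJ} is well posed for uniformly continuous initial data \cite[Theorem 2.8]{DK}.
\item[(ii)] Lipschitz subsolutions and supersolutions satisfy the comparison principle, on bounded domains and on $\R^d$ \cite[Section 1.2]{Dav1}.
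\item[(iii)] We have $|\partial_tu_\theta|\le C(1+|\theta|)^\gamma$ and $|Du_\theta|\le C(1+|\theta|)$, with $C$ deterministic. See \cite[Proposition 3.5]{AT2} and \cite[Proposition 1.6]{Dav1}.
\item[(iv)] Homogenization for all linear initial data implies homogenization for all uniformly continuous initial data \cite[Theorem 3.1]{DK}.
\end{itemize}

\section{Results}

\subsection{The lower and upper effective Hamiltonians}

\begin{definition}
Continuous functions $h^-\le h^+$ on $\R^d$ form a \emph{saddle pair} if the following hold for every closed ball $B$, with $\theta$ denoting its center:
\begin{align*}
&h^-(\theta)<\min_Bh^+\quad\Longrightarrow\quad\theta\in\conv\{q\in\partial B:\ h^-(q)\le h^-(\theta)\},\tag{S$^-$}\\
&h^+(\theta)>\max_Bh^-\quad\Longrightarrow\quad\theta\in\conv\{q\in\partial B:\ h^+(q)\ge h^+(\theta)\}.\tag{S$^+$}
\end{align*}
\end{definition}

The conditions are void where $h^-=h^+$. Where $h^-<h^+$, they forbid the sublevel sets of $h^-$ and the superlevel sets of $h^+$ from having extreme points, even locally.

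\begin{theorem}[Characterization]\label{thm:main}
Let $d\ge1$.
\begin{itemize}
\item[(a)] For every medium, $\HL,\HU\in\cH$ and $(\HL,\HU)$ is a saddle pair.
\item[(b)] Let $h^\pm\in\cH$ form a saddle pair, and let $A\ge0$ be any constant matrix. There is a smooth, stationary and mixing field $\chi$ with values in $[0,1]$ such that the medium
\[
H(p,x,\omega)=(1-\chi(x,\omega))\,h^-(p)+\chi(x,\omega)\,h^+(p)
\]
has $\HL=h^-$ and $\HU=h^+$.
\end{itemize}
\end{theorem}

The proof of (b) gives more. Almost surely, $\ell_t\to h^-$ at all slopes along one sequence of times, and $\ell_t\to h^+$ at all slopes along another.

\begin{example}
Let $d\ge2$, and let $h\in\cH$ equal $|p_1|-|p_2|$ on the set $\{\sum_i|p_i|\le1\}$. Put $h^\pm=h\pm(1-\sum_i|p_i|)^+$. On that set $h^-$ does not depend on $p_2$, and $h^+$ does not depend on $p_1$. Hence $(h^-,h^+)$ is a saddle pair.
\end{example}

\begin{remark}
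Part (a) contains the two main known positive results, and its proof does not use subadditivity.

If $d=1$, every point of the open set $\{\HL<\HU\}$ is a local maximum of $\HL$ and a local minimum of $\HU$. Both functions are then constant on each component of this set. A component can therefore have no endpoint, and coercivity shows that the set is empty.

In any dimension, the martingale in the proof of Lemma \ref{lem:pattern} shows that $\theta$ lies in the closed convex hull of $\{\HU\le\HL(\theta)+\ep\}$ for every $\ep>0$. So the equation homogenizes whenever $\HU$ is quasiconvex. This is the case when $H$ is convex in $p$, since $u_\theta$ is then convex in $\theta$.
\end{remark}

\subsection{Homogenization in the plane}

\begin{theorem}[Star-shaped Hamiltonians]\label{thm:plane}
Let $d=2$. Suppose that a medium satisfies, for some $\lambda_0\in\R$,
\begin{equation}\label{star}
H(sp,x,\omega)\le sH(p,x,\omega)+(1-s)\lambda_0\qquad\text{for all $s\in[0,1]$ and all $p,x,\omega$.}
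\end{equation}
Then $\HL(\theta)=\HU(\theta)$ whenever $\HU(\theta)>\lambda_0$ or $\HL(\theta)\ge\lambda_0$. In particular, \eqref{HJ} homogenizes in each of the following cases.
\begin{itemize}
\item[(a)] $H$ is positively homogeneous of degree $\gamma$ in $p$.
\item[(b)] $H=G(p)+\beta V(x,\omega)$, where $0\le G(sp)\le sG(p)$ for $s\in[0,1]$, and $V$ has hills.
\end{itemize}
\end{theorem}

In (a) and (b), the sublevel sets of $H$ may be far from convex. Condition \eqref{star} holds with some $\lambda_0$ as soon as $p\cdot D_pH-H$ is bounded below. For all such planar equations, homogenization can fail only on a bounded set of slopes.

\subsection{Controlled Brownian motion in random potential}

\begin{theorem}[The critical dimension]\label{thm:control}
Consider \eqref{model} with any $c,\beta>0$.
\begin{itemize}
\item[(a)] Let $d=2$ and $\frac12|\theta|^2-c|\theta|\ge\beta$. For every stationary ergodic Lipschitz $V$ with values in $[0,1]$, $\ell_t(\theta,\cdot)$ converges almost surely to a constant.
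\item[(b)] Let $d\ge3$ and $|\theta|>2c$. There is a smooth stationary ergodic $V$ with values in $[0,1]$, which has hills and valleys, such that $\HL(\theta)<\HU(\theta)$.
\end{itemize}
\end{theorem}

Part (b) shows that the hypotheses of \cite{YZ,KYZ} do not suffice in higher dimensions, in either the weak or the strong control regime. The failure occurs for arbitrarily small $\beta$, and at slopes near which $H$ is strictly convex and agrees with its convex envelope. We do not settle the planar problem \eqref{model} on the bounded set of slopes left out of part (a).

\subsection{Some previous results}

For convex Hamiltonians, homogenization was proved in \cite{Sou,RT} for first-order equations and in \cite{LS,KRV,AT1} for viscous ones. First-order quasiconvex equations were treated in \cite{AS}. In one dimension convexity is not needed. This was shown in \cite{ATY2,Gao} without viscosity. With viscosity, the line of work that began with \cite{DK,YZ,KYZ} led to the general results of Davini \cite{Dav2} and Kosygina and Yilmaz \cite{KY1}, which Jin \cite{Jin} extended to degenerate diffusions.

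For $d\ge2$, the positive nonconvex results that we know of are of two kinds. Some concern Hamiltonians assembled from convex or quasiconvex pieces \cite{ATY1,Jin}, or media with rotational symmetry \cite{CS}. Others assume a finite range of dependence. These include the work of Armstrong and Cardaliaguet \cite{AC} on homogeneous Hamiltonians, of Feldman and Souganidis \cite{FS} on first-order star-shaped ones, and of Davini, Saona and Ziliotto \cite{DSZ} on oriented ones. Theorem \ref{thm:plane} shows that, for superlinear homogeneous Hamiltonians in the plane, ergodicity alone is enough.

The counterexamples of \cite{Zil,FS} were extended to viscous equations by Feldman, Fermanian and Ziliotto \cite{FFZ}. Jin \cite{Jin} gave a viscous quasiconvex counterexample, using the loss of quasiconvexity in periodic homogenization found in \cite{KY2}. These works show that $\HL<\HU$ can occur, but do not describe the possible pairs.

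Our proofs borrow several ideas. Cardaliaguet and Souganidis \cite{CS} obtained correctors at extreme points of the \emph{convex hull} of a sublevel set. Their principle, that extremality forces a stationary limit to have the right slope, underlies Theorem \ref{thm:main}(a). The difficulty here is to make it local. The use of ever larger and sparser structures that overwrite one another comes from \cite{Zil,FS}, and the laminations in Section \ref{sec:suff} are standard in convex integration \cite{DM}. In Section \ref{sec:3d} we first create a saddle by periodic homogenization and then perturb the medium, as in \cite{KY2,Jin}. Theorem \ref{thm:main}(b) is in the spirit of the realization theorem of H\"aggstr\"om and Meester \cite{HM} for first passage percolation.

\section{Summary of the proofs}

\subsection{Necessity}
Along the times that realize $\HL(\theta)=\lambda$, we obtain supersolutions $F[w]\le\lambda+\ep$ on large balls. A stationary limit of them, with slope $q$, gives $\HU(q)\le\lambda+\ep$. However, $q$ may be far from $\theta$. To keep it close, we touch $w$ from below by cones with slopes in a small ball $B$ around $\theta$. If a cone touches $w$ far from its vertex, then its slope at the contact point nearly satisfies $\HL\le\lambda$. If (S$^-$) fails, all such slopes lie on one side of $\theta$. An averaging argument then shows that a positive fraction of the cones touch near their vertices. This property survives in the stationary limit and forces $q\in B$.

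\subsection{Sufficiency}
Condition (S$^-$) lets us run a martingale from $\theta$ that stays in $\{h^-\le h^-(\theta)\}$ until $h^+$ has dropped to about $h^-(\theta)$. We realize this martingale as the gradient of a test function. The test function is a supersolution for $h^-$ everywhere, and for $h^+$ outside a set of tiny volume. It is thus enough to prescribe $\chi$ on that set, and the prescriptions at different scales hardly interfere.

\subsection{The plane}
Under \eqref{star}, the level sets of $\HL$ and $\HU$ are star-shaped curves. Where they separate, the outer curve must bend inward and the inner curve must bend outward. This is impossible.

\subsection{Dimension three and higher}
A potential of tiny oscillation, spread over many scales, can bend the gradient of a solution until it vanishes along a segment. There the solution feels the concave corner of $-c|p|$, and a level surface of the periodic effective Hamiltonian becomes saddle-shaped. The field from Section \ref{sec:suff} then destroys homogenization. Hills and valleys are inserted last.

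\section{Comparison at large scales}\label{sec:comp}

By stationarity, $u_q(t,z,\omega)=q\cdot z+t\,\ell_t(q,T_z\omega)$.

\begin{lemma}\label{lem:unif}
Almost surely, the limits in \eqref{rates} are given for all $\theta$ by deterministic functions in $\cH$. For $M,N\ge1$ and $\eta>0$, let $\Omega(M,N,\eta)$ be the event that
\[
\HL(q)-\eta\le\ell_t(q,T_z\omega)\le\HU(q)+\eta\qquad\text{for all }t\ge N,\ |z|\le Mt,\ |q|\le M.
\]
Then $\PP(\Omega(M,N,\eta))\uparrow1$ as $N\to\infty$.
\end{lemma}

\begin{proof}
Comparison with affine functions, and with $u_q+(q'-q)\cdot x\pm Ct$, shows that $\ell_t(\cdot,\omega)$ satisfies the bounds defining $\cH$, uniformly in $t$ and $\omega$. For $|q|\le M$,
\begin{equation}\label{lipz}
|\ell_t(q,T_z\omega)-\ell_t(q,T_{z'}\omega)|\le C|z-z'|/t.
\end{equation}
Ergodicity gives the first assertion. By equicontinuity in $q$, there is an $N_0$ such that the following event $\Omega'$ has positive probability: $\HL(q)-\eta/2\le\ell_t(q,\omega)\le\HU(q)+\eta/2$ for all $t\ge N_0$ and $|q|\le M$. Apply the ergodic theorem on the dilates of finitely many small balls that cover $\overline B_M$. Almost surely, for large $t$, every $|z|\le Mt$ is within $\eta t/(2C)$ of some $z'$ with $T_{z'}\omega\in\Omega'$. Now use \eqref{lipz}.
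\end{proof}

Together with fact (iv), this shows that \eqref{HJ} homogenizes when $\HL=\HU$.

\begin{lemma}\label{lem:local}
For every $L\ge1$ there is a constant $C_L$ with the following property. Let $|q|,|\lambda|\le L$, $K,t\ge1$ and $E\ge0$. Let $w$ be $L$-Lipschitz on $B(z,Kt)$, and suppose that on this ball
\[
F[w]\le\lambda\qquad\text{and}\qquad w(y)\ge w(z)+q\cdot(y-z)-E.
\]
Then
\[
\ell_t(q,T_z\omega)\le\lambda+E/t+C_L(1/K+1/t).
\]
Likewise, if $F[w]\ge\lambda$ and $w(y)\le w(z)+q\cdot(y-z)+E$, then $\ell_t(q,T_z\omega)\ge\lambda-E/t-C_L(1/K+1/t)$.
\end{lemma}

\begin{proof}
Choose $C_1\geq1$ with $|\partial_su_q|\le C_1$ for $|q|\le L$, and put $\eta=(C_1+L)/K$. For a suitable $C_2=C_2(L)$, the function
\[
w(y)-w(z)+q\cdot z+E+\eta\sqrt{1+|y-z|^2}+(\lambda+C_2\eta)s
\]
is a supersolution for $(s,y)\in(0,t)\times B(z,Kt)$. It dominates $u_q$ on the parabolic boundary. Compare the two at $(t,z)$. The second statement is symmetric.
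\end{proof}

\section{Necessity of the saddle condition}\label{sec:nec}

\begin{proposition}\label{prop:nec}
Let $B$ be the closed ball with center $\theta$ and radius $\rho$, and let $\lambda=\HL(\theta)$. Suppose that, for some unit vector $e$, we have $\HL(q)>\lambda$ for all $q\in\partial B$ with $(q-\theta)\cdot e\ge0$. Then $\min_B\HU\le\lambda$.
\end{proposition}

\begin{proof}
Replacing $H$ by $H(\theta+\cdot)$, we may assume that $\theta=0$. By compactness there is $\kappa\in(0,1)$ such that
\begin{equation}\label{cap}
\HL(q)\ge\lambda+3\kappa\qquad\text{whenever }|q|=\rho\text{ and }q\cdot e\ge-\kappa\rho.
\end{equation}
Let $L\ge\max(\rho,|\lambda|+1)$ be a Lipschitz constant for $u_0$. Choose $K\ge1$ with $C_L/K\le\kappa/4$. Next choose $0<\tau\le1/K$ with $\rho K^2\tau/2\le\kappa/4$, and set $M=\max(1/\tau,\rho)$. Finally choose $N\ge\max(1,4C_L/\kappa)$ so that $\Omega_*=\Omega(M,N,\kappa)$ has probability greater than $1-\kappa/6$. Let
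\[
U=\{x:\ 0<x\cdot e<1,\ |x-(x\cdot e)e|<\kappa/4\}\subset B_2.
\]
Fix $\omega$ for which the conclusions of Lemma \ref{lem:unif} hold. We also require that the ergodic averages over the dilates of $U$ converge, for the indicator of $\Omega_*$ and for all continuous functions on $\Omega$. Choose $t_n\to\infty$ with $\ell_{t_n}(0,\omega)\to\lambda$, and fix $\ep\in(0,\kappa)$.

\emph{Step 1: Time-independent supersolutions.} Define
\[
w_n(x)=\min_{t_n/2\le s\le2t_n}\Big[u_0(s,x)-\lambda s+\frac\ep{2t_n}(s-t_n)^2\Big].
\]
This function is $L$-Lipschitz. By Lemma \ref{lem:unif}, $u_0(s,x)-\lambda s\ge-o(t_n)$ uniformly for these $s$ and for $|x|\le t_n$. Hence
\begin{equation}\label{touch}
w_n(0)\le o(t_n),\qquad\inf_{|x|\le t_n}w_n(x)\ge-o(t_n).
\end{equation}
Put $R_n=\ep t_n/(160L)$. On $B_{10R_n}$ we have $w_n\le\ep t_n/16+o(t_n)$. At the two endpoints of the time interval, the bracket is at least $\ep t_n/8-o(t_n)$. So for large $n$ the minimum is attained at an interior time. If a smooth $\varphi$ touches $w_n$ from below at $x$, then $\varphi+\lambda s-\ep(s-t_n)^2/(2t_n)$ touches $u_0$ from below at that time and at $x$. Therefore
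\begin{equation}\label{static}
F[w_n]\le\lambda+\ep\qquad\text{in }B_{10R_n}.
\end{equation}

\emph{Step 2: The envelope by cones.} Let
\[
\tilde w_n(x)=\min_{|y|\le10R_n}\big[w_n(y)+\rho|x-y|\big].
\]
It is $\rho$-Lipschitz, and by \eqref{touch},
\[
-o(R_n)\le\tilde w_n(x)\le\rho|x|+o(R_n).
\]
In particular, for $x\in R_nU$ and large $n$, every minimizer $y$ satisfies $|x-y|\le3R_n$.

Integrating along the direction $e$, we see that the average of $e\cdot D\tilde w_n$ over $R_nU$ is at least $-\rho\kappa/4-o(1)$. Since $e\cdot D\tilde w_n\le\rho$, the set where $e\cdot D\tilde w_n\ge-\kappa\rho$ occupies a fraction at least $\kappa/3$ of $R_nU$ for large $n$. Hence the set
\[
U_n=\{x\in R_nU:\ D\tilde w_n(x)\text{ exists},\ e\cdot D\tilde w_n(x)\ge-\kappa\rho,\ T_x\omega\in\Omega_*\}
\]
occupies a fraction at least $\kappa/6$.

\emph{Step 3: Cones with vertex in $U_n$ touch near the vertex.} Let $x\in U_n$, let $y$ be a minimizer, and put $r=|x-y|$. We claim that $r\le N/\tau$. Suppose not. The function $w_n(y)+\rho|\cdot-y|$ touches $\tilde w_n$ from above at $x$. So $q:=D\tilde w_n(x)$ equals $\rho(x-y)/r$, and \eqref{cap} applies to $q$.

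Put $t=\tau r>N$. The ball $B(y,Kt)$ lies in $B(y,r)\subset B_{8R_n}$. For $y'$ in this ball, the minimality of $y$ gives
\[
w_n(y')-w_n(y)\ge\rho\big(r-|x-y'|\big)\ge q\cdot(y'-y)-\frac{\rho|y'-y|^2}{2r}\ge q\cdot(y'-y)-\frac\kappa4t.
\]
By \eqref{static} and Lemma \ref{lem:local},
\[
\ell_t(q,T_y\omega)\le\lambda+\ep+3\kappa/4<\lambda+2\kappa.
\]
On the other hand, $T_x\omega\in\Omega_*$ and $|y-x|\le Mt$. Thus $\ell_t(q,T_y\omega)\ge\HL(q)-\kappa\ge\lambda+2\kappa$. This contradiction proves the claim.

It follows that $\tilde w_n(x)\ge w_n(x)-LN/\tau$ for $x\in U_n$. By the definition of $\tilde w_n$,
\begin{equation}\label{contact}
w_n(x+z)-w_n(x)\ge-\rho|z|-LN/\tau\qquad\text{for }x\in U_n,\ |z|\le8R_n.
\end{equation}

\emph{Step 4: The stationary limit.} Consider the compact space of pairs $(\omega',w)$, where $\omega'\in\Omega$ and $w$ is an $L$-Lipschitz function on $\R^d$ with $w(0)=0$. The group $\R^d$ acts on it by $(\omega',w)\mapsto(T_x\omega',w(x+\cdot)-w(x))$. Let $\mu_n$ be the law of $(T_x\omega,w_n(x+\cdot)-w_n(x))$ when $x$ is uniform on $R_nU$. Let $\mu$ be a subsequential weak limit. Then $\mu$ is invariant, and its first marginal is $\PP$.

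On any fixed ball, the inequalities \eqref{static} and \eqref{contact} define closed sets of pairs. For \eqref{static}, this is the stability of viscosity supersolutions. Hence $F[w]\le\lambda+\ep$ on $\R^d$, in the medium $\omega'$, for $\mu$-almost every pair. Also, with $\mu$-probability at least $\kappa/6$,
\begin{equation}\label{cone}
w(z)\ge-\rho|z|-LN/\tau\qquad\text{for all }z\in\R^d.
\end{equation}
By the ergodic theorem for Lipschitz functions with stationary increments, $w(z)=q\cdot z+o(|z|)$ for $\mu$-almost every pair. The vector $q$ may depend on the pair.

Choose a pair that has all these properties, and for which the limits \eqref{rates} in the medium $\omega'$ equal $\HL$ and $\HU$. By \eqref{cone}, $|q|\le\rho$. Apply Lemma \ref{lem:local} at $z=0$ with any fixed $K'$ in place of $K$, and with $E=o(t)$. Letting $t\to\infty$ and then $K'\to\infty$ gives $\HU(q)\le\lambda+\ep$. Since $\ep$ is arbitrary, the proposition follows.
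\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
Lemma \ref{lem:unif} gives $\HL,\HU\in\cH$. Suppose that $\theta$ is not in the convex hull of the compact set $\{q\in\partial B:\HL(q)\le\HL(\theta)\}$. A separating hyperplane then provides a vector $e$ as in Proposition \ref{prop:nec}. This proves (S$^-$). The proof of the proposition uses only the Lipschitz bounds, stability and Lemmas \ref{lem:unif} and \ref{lem:local}, all of which are symmetric under $u\mapsto-u$. Applying it to $-u$ proves (S$^+$).
\end{proof}

\section{Sufficiency of the saddle condition}\label{sec:suff}

\subsection{Test functions}

\begin{lemma}\label{lem:pattern}
Let $h^\pm\in\cH$ form a saddle pair, and let $\theta\in\R^d$ and $\ep\in(0,1)$. There are $\phi\in C_c^\infty(B_3)$ with $|\phi|\le\ep$, and a compact set $Z\subset\overline B_3$ with $|Z|\le\ep$, such that
\begin{equation}\label{patminus}
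h^-(\theta+D\phi)\le h^-(\theta)+\ep\ \text{ in }B_3,\qquad h^+(\theta+D\phi)\le h^-(\theta)+\ep\ \text{ in }B_3\setminus Z.
\end{equation}
There is another such pair $(\phi,Z)$ for which
\begin{equation}\label{patplus}
h^+(\theta+D\phi)\ge h^+(\theta)-\ep\ \text{ in }B_3,\qquad h^-(\theta+D\phi)\ge h^+(\theta)-\ep\ \text{ in }B_3\setminus Z.
\end{equation}
In both cases $|D\phi|$ is bounded independently of $\ep$.
\end{lemma}

\begin{proof}
Let $\lambda=h^-(\theta)$ and let $\Lambda=\{h^-\le\lambda\}$, which is compact. Choose $\rho\in(0,1)$ so that, on the $3$-neighborhood of $\Lambda$, the functions $h^\pm$ vary by at most $\ep$ over distances up to $2\rho$.

We define a Markov chain in $\Lambda$ with $q_0=\theta$. If $h^+(q_k)\le\lambda+\ep$, the chain stops. Otherwise $h^+>\lambda\ge h^-(q_k)$ on the closed ball of radius $\rho$ around $q_k$. By (S$^-$), $q_k$ is a convex combination of finitely many points of $\Lambda$ at distance $\rho$ from it. The chain jumps to these points with the corresponding probabilities. It is a martingale, so
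\[
N\rho^2\,P(\text{the chain makes at least $N$ jumps})\le E|q_N-\theta|^2\le(\operatorname{diam}\Lambda)^2.
\]
Choose $N$ so that this probability is less than $\ep/(2|B_3|)$.

Apply Lemma \ref{lem:lam} in $B_3$ to the first jump. In each of the resulting open sets apply it to the next jump, and continue for $N$ steps. Let $\phi$ be the sum of the finitely many functions obtained. At every point, $\theta+D\phi$ is within $2\rho$ of a state of the chain, which gives the first inequality in \eqref{patminus}. If the errors in Lemma \ref{lem:lam} are small enough, then $|\phi|\le\ep$, and $\theta+D\phi$ equals a stopping state on an open set of measure at least $|B_3|-\ep$. Let $Z$ be the complement of that set in $\overline B_3$.

For \eqref{patplus}, take $\lambda=h^+(\theta)$ and again $\Lambda=\{h^-\le\lambda\}$. Stop when $h^-(q_k)\ge\lambda-\ep$, and otherwise jump according to (S$^+$). The chain stays in $\{h^+\ge\lambda\}$. It jumps only from points of $\Lambda$, so it stays within distance $\rho$ of $\Lambda$. The rest is unchanged.
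\end{proof}

\subsection{A sparse random field}

\begin{lemma}\label{lem:field}
Let $Z_n\subset\overline B_3$ be compact sets with $|Z_n|<2^{-n}$. Put $\iota_n=0$ for even $n$ and $\iota_n=1$ for odd $n$. If $R_n$ increases fast enough, there is a stationary field $\chi$ with the following properties.
\begin{itemize}
\item[(i)] It takes values in $[0,1]$ and has bounded derivatives of all orders. It is a translation-equivariant function of a marked Poisson process, and hence is mixing.
\item[(ii)] Almost surely, for infinitely many even $n$ and infinitely many odd $n$, there is $y_n\in B_{R_n}$ such that $\chi=\iota_n$ on $B_{R_n}\cap(y_n+R_nZ_n)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Pi_n$ be independent Poisson processes with intensities $R_n^{-d}$, and let $S_n=\Pi_n+R_nZ_n+\overline B_1$. The probability that $S_n$ meets $B_{R_{n-1}+1}$ is at most $|Z_n+B_{(R_{n-1}+2)/R_n}|$. As $Z_n$ is compact, this is less than $2^{-n}$ when $R_n$ is large. So almost surely $S_n$ misses $B_{R_{n-1}+1}$ for all large $n$.

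Set $\chi_0(x)=\iota_n$ for the largest $n$ with $x\in S_n$, and $\chi_0(x)=0$ if there is none. Let $\chi$ be the convolution of $\chi_0$ with a smooth probability density supported in $B_1$. The events $\{\Pi_n\cap B_{R_n}\ne\emptyset\}$ are independent and have the same positive probability. They therefore occur for infinitely many $n$ of each parity. When such an $n$ is large, no $S_k$ with $k>n$ meets $B_{R_n+1}$, and any $y_n\in\Pi_n\cap B_{R_n}$ satisfies (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
For any choice of $\chi$ we have $h^-\le H\le h^+$, so $h^-\le\ell_t\le h^+$. Enumerate $\mathbb Q^d=\{\theta_1,\theta_2,\dots\}$. For $j\le n$, apply Lemma \ref{lem:pattern} to $\theta_j$ with $\ep=4^{-n}$. Use \eqref{patminus} if $n$ is even and \eqref{patplus} if $n$ is odd. Let $\phi_{n,j}$ be the resulting functions, and let $Z_n$ be the union of the $n$ exceptional sets. Then $|Z_n|<2^{-n}$. Take $\chi$ from Lemma \ref{lem:field}, with $R_n\ge n^2$ and $R_n\ge n\max_j\|D^2\phi_{n,j}\|_\infty$.

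Fix $j$, and let $n\ge j$ be an even index as in Lemma \ref{lem:field}(ii). Put
\[
w(x)=\theta_j\cdot x+R_n\phi_{n,j}\big((x-y_n)/R_n\big).
\]
In $B_{R_n}$ we have $H=h^-$ on $y_n+R_nZ_n$, and $H\le h^+$ elsewhere. By \eqref{patminus},
\[
F[w]\le h^-(\theta_j)+4^{-n}+C/n\qquad\text{in }B_{R_n}.
\]
Apply Lemma \ref{lem:local} with $z=0$, $K=n$, $t=R_n/n$ and $E=2R_n4^{-n}$. It gives $\ell_t(\theta_j,\omega)\le h^-(\theta_j)+C_j/n$. By equicontinuity, $\ell_t\to h^-$ at every slope along these times. In the same way, $\ell_t\to h^+$ along the times given by the odd indices.
\end{proof}

\section{Homogenization in the plane}\label{sec:plane}

\begin{proof}[Proof of Theorem \ref{thm:plane}]
Subtracting a constant from $H$, we may assume that $\lambda_0=0$. By \eqref{star}, $su_\theta$ is a supersolution with initial data $s\theta\cdot x$. Hence
\begin{equation}\label{effstar}
\HL(s\theta)\le s\HL(\theta),\qquad\HU(s\theta)\le s\HU(\theta)\qquad(0\le s\le1).
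\end{equation}
Suppose that the first assertion fails. Then $\HL(\theta_0)<\lambda<\HU(\theta_0)$ for some $\theta_0$ and some $\lambda>0$.

By \eqref{effstar} and coercivity, each of $\HL$ and $\HU$ crosses the level $\lambda$ exactly once on every ray from the origin. So $\{\HL=\lambda\}$ and $\{\HU=\lambda\}$ are graphs, in polar coordinates, of continuous positive functions $r_{\rm out}$ and $r_{\rm in}$ of the angle. We have $r_{\rm out}\ge r_{\rm in}$, with strict inequality at the angle of $\theta_0$. Let $I\subset\R$ be the maximal open interval around that angle on which $r_{\rm out}>r_{\rm in}$. Put
\[
\Lambda^-=\{\HL\le\lambda\},\qquad\Lambda^+=\{\HU\ge\lambda\}.
\]
At a boundary point of $\Lambda^-$ or $\Lambda^+$ with angle in $I$, we have $\HL<\HU$. By Theorem \ref{thm:main}(a), such a point is a convex combination of other, arbitrarily close, points of the same set. The same is obviously true of interior points. Consequently:
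\begin{itemize}
\item[($*$)] the restriction of a strictly convex function to $\Lambda^-$, or to $\Lambda^+$, has no local maximum at a nonzero point with angle in $I$.
\end{itemize}

We first show that $I$ has length less than $\pi$. Otherwise the angles of some open half-plane $\{\nu\cdot q>0\}$ all belong to $I$. For small $\eta>0$, the maximum of $\nu\cdot q+\eta|q|^2$ over $\Lambda^-\cap\{\nu\cdot q\ge0\}$ is attained in the open half-plane. This contradicts ($*$).

The two curves therefore meet at the two endpoints of $I$. Let $\{\nu\cdot q=1\}$ be the line through these two meeting points, and let $S$ be the closed sector with angles in $\overline I$.

Suppose that $\nu\cdot q>1$ somewhere on the outer arc. For small $\eta$, maximize $\nu\cdot q+\eta|q|^2$ over $\Lambda^-\cap S$. We have $\nu\cdot q\le1$ on $\Lambda^-\cap\partial S$, so the maximum is attained in the interior of $S$. This contradicts ($*$).

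Suppose that $\nu\cdot q<1$ somewhere on the inner arc. For small $\eta$, maximize $-\nu\cdot q+\eta|q|^2$ over the part of $\Lambda^+$ in the triangle $S\cap\{\nu\cdot q\le1\}$. The set $\Lambda^+$ meets the boundary of this triangle only where $\nu\cdot q=1$. So the maximum is attained in the interior of the triangle, which again contradicts ($*$).

Thus $r_{\rm out}\le r_{\rm in}$ on $I$, contrary to the definition of $I$. This proves the first assertion.

In case (a), $H\ge0$ by coercivity and homogeneity. So \eqref{star} holds with $\lambda_0=0$, and $\HL\ge0$.

In case (b), \eqref{star} holds with $\lambda_0=\beta$, and it remains to check that $\HL\ge\beta$. Given $\theta$, choose $k>|\theta|$ with $G\ge\beta$ on $\partial B_k$. For $h<1$ and $R>0$, there is almost surely a ball $B(y,R)$ on which $V\ge h$. Let $w$ be a smooth function that equals $-k|x-y|$ outside this ball and satisfies $|D^2w|\le Ck/R$. Then $F[w]\ge\beta h-Ck/R$ on $\R^2$, and $w-\theta\cdot x$ is bounded above. Comparison gives $\HL(\theta)\ge\beta h-Ck/R$. Let $h\to1$ and $R\to\infty$.
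\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:control}(a)]
The Hamiltonian \eqref{model} satisfies \eqref{star} with $\lambda_0=\beta$. Moreover, $\HL(\theta)\ge\frac12|\theta|^2-c|\theta|\ge\beta$.
\end{proof}

\section{Controlled Brownian motion in dimension three and higher}\label{sec:3d}

We now prove Theorem \ref{thm:control}(b). Write
\[
G(p)=\tfrac12|p|^2-c|p|,\qquad F_0[w]=\tfrac12\Delta w+G(Dw).
\]
Fix $\vartheta>2c$, and put $\lambda=G(\vartheta e_1)>0$ and $\eta=\min(\beta,\lambda)/8$. By rotation invariance it is enough to treat one slope of length $\vartheta$. It is also enough to construct a potential $W$, in place of $\beta V$, with values in some interval of length $\beta$ and with hills and valleys at its two ends.

\subsection{A periodic potential with a saddle}

The following lemma is proved in Appendix \ref{app:lens}.

\begin{lemma}\label{lem:lens}
There are $R>2$ and $\phi\in C^\infty(\R^2)$, even in $x_2$, such that $\phi=\vartheta x_1$ outside $B_{R-1}$, $|F_0[\phi]-\lambda|\le\eta$ everywhere, and
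\begin{equation}\label{lensgrad}
|D\phi(x)|\ge|x_2|/C\ \text{ in }B_R,\qquad|D\phi(x)|\le C|x_2|\ \text{ in }B_1.
\end{equation}
\end{lemma}

For $N\ge10R$, let $\T=\R^2/N\mathbb Z^2$, and write $\langle\cdot\rangle$ for the average over $\T$. Let $\phi_N$ agree with $\phi$ on $[-N/2,N/2]^2$ and be such that $\phi_N-\vartheta x_1$ is a function on $\T$. For small $r>0$, set
\[
w_0(x)=\sqrt{1-r^2/\vartheta^2}\;\phi_N(x_1,x_2)+rx_3,\qquad\theta=\sqrt{\vartheta^2-r^2}\,e_1+re_3.
\]
Then $|\theta|=\vartheta$, the function $w_0-\theta\cdot x$ is periodic, and $|F_0[w_0]-\lambda|\le2\eta$ for small $r$. Since $|Dw_0|\ge r$, the function $G$ is smooth near the range of $Dw_0$.

Let $b=DG(Dw_0)$ and $\cL=\frac12\Delta+b\cdot D$. Let $m>0$ be the invariant density of $\cL$ on $\T$ with $\langle m\rangle=1$, and put $v=\langle bm\rangle\in\R^d$. For $\xi\perp v$, the Fredholm alternative gives a smooth $g_\xi$ on $\T$ with $\cL g_\xi=-b\cdot\xi$. Define
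\[
z_\xi=\xi+Dg_\xi,\qquad Q(\xi)=\big\langle D^2G(Dw_0)[z_\xi,z_\xi]\,m\big\rangle.
\]
With $|z\wedge p|^2=|z|^2|p|^2-(z\cdot p)^2$, we have
\begin{equation}\label{hess}
D^2G(p)[z,z]=|z|^2-c\,|z\wedge p|^2/|p|^3.
\end{equation}

\begin{lemma}\label{lem:Q}
For suitable $N$ and $r$, there are $\xi_+,\xi_-\perp v$ with $Q(\xi_\pm)=\pm20$.
\end{lemma}

\begin{proof}
As $Q$ is a quadratic form, it suffices to show that it takes both signs. Balls in this proof are two-dimensional. In Steps 1 and 2, the constants do not depend on $N$ or on small $r$.

\emph{Step 1: The invariant density.} The drift $b$ is bounded, and it is constant outside $B_R$. So the equation $\frac12\Delta m=\operatorname{div}(bm)$ obeys the maximum and minimum principles on $\T\setminus B_R$. Harnack's inequality \cite[Theorem 8.20]{GT} compares the values of $m$ on $\overline B_R$. Therefore $1/C\le m\le C$. Expanding $\langle m\,\cL(g_\xi^2)\rangle=0$ gives
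\begin{equation}\label{energy}
\int_\T|Dg_\xi|^2m=2\int_\T g_\xi\,(b\cdot\xi)\,m.
\end{equation}

\emph{Step 2: A positive direction.} By symmetry, $m$ is even in $x_2$ and $b_2$ is odd. So $e_2\perp v$, and we may take $g=g_{e_2}$ odd in $x_2$. In particular, $g$ has mean zero on every centered ball. Since $b_2=0$ outside $B_R$, \eqref{energy} and Poincar\'e's inequality on $B_R$ give $\|Dg\|_{L^2(\T)}\le C$. The Sobolev embeddings and the interior $W^{2,4}$ estimate \cite[Theorem 9.11]{GT} then give $\|g\|_{C^{1,1/2}(B_R)}\le C$. As $\partial_1g=0$ on $\{x_2=0\}$, the vector $z=z_{e_2}$ satisfies
\[
|z|\le C,\qquad z_1^2\le C|x_2|,\qquad z_j=0\ \ (j\ge3)\qquad\text{in }B_R.
\]
Let $p=Dw_0(x)$ and $a=|\partial_1\phi(x_1,0)|+r$. By evenness, $\partial_1\phi(x)=\partial_1\phi(x_1,0)+O(x_2^2)$. Together with \eqref{lensgrad}, this gives
\[
|p|\ge(a+|x_2|)/C,\qquad|p_1|+r\le a+Cx_2^2\qquad\text{in }B_R.
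\]
Since $|z\wedge p|\le|z_1||p|+|z_2|(|p_1|+r)$, we obtain
\[
\frac{|z\wedge p|^2}{|p|^3}\le C+\frac{Ca^2}{(a+|x_2|)^3}\qquad\text{in }B_R.
\]
The integral of the right-hand side over $B_R$ is at most $C$, because $\int_\R a^2(a+|x_2|)^{-3}dx_2=1$. Outside $B_R$ we have $|p|=\vartheta>2c$, so \eqref{hess} is at least $|z|^2/2$ there. Finally, $\langle|z|^2\rangle\ge1$ by Jensen's inequality. Altogether,
\[
N^2Q(e_2)\ge N^2/C-C.
\]
We fix $N$ so that the right-hand side is positive.

\emph{Step 3: A negative direction.} Let $r\to0$. We have $\cL w_0=F_0[w_0]+\frac12|Dw_0|^2\ge\lambda/2$, so
\[
v\cdot\theta=\langle m\,\cL w_0\rangle\ge\lambda/2.
\]
The component $b_3=r-cr/|Dw_0|$ is bounded and tends to zero almost everywhere. Hence $v_3\to0$ and $\liminf v_1>0$. The vector $\xi=e_3-(v_3/v_1)e_1$ is orthogonal to $v$, and $b\cdot\xi\to0$ in $L^4(\T)$. By \eqref{energy} and the $W^{2,4}$ estimate on the fixed torus, $Dg_\xi\to0$ uniformly. Thus $z_\xi\to e_3$ uniformly. Fatou's lemma and \eqref{lensgrad} yield
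\[
\liminf_{r\to0}\int_{B_1}\frac{|z_\xi\wedge Dw_0|^2}{|Dw_0|^3}\ge\int_{B_1}\frac1{|D\phi|}=\infty.
\]
By \eqref{hess}, $Q(\xi)\to-\infty$.
\end{proof}

Fix $N$, $r$ and $\xi_\pm$ as in the lemma. Write $g_\pm=g_{\xi_\pm}$ and $z_\pm=z_{\xi_\pm}$, and solve on $\T$
\[
\cL\psi_\pm=\pm10-\tfrac12D^2G(Dw_0)[z_\pm,z_\pm].
\]
This is possible because the right-hand side has mean zero with respect to $m$. Taylor's formula gives, uniformly in $x$,
\begin{equation}\label{taylor}
F_0\big[w_0+\tau(\xi_\pm\cdot x+g_\pm)+\tau^2\psi_\pm\big]=F_0[w_0]\pm10\tau^2+O(\tau^3).
\end{equation}
Fix $\delta>0$ with $5\delta\le2\eta$, so small that the error term is at most $\delta$ in absolute value for $|\tau|\le\sqrt\delta$.

\subsection{Barriers}\label{sec:barriers}

We attach the sign $+$ to odd $n$ and the sign $-$ to even $n$. Let $\Gamma_n$ be a smoothed periodic sawtooth with $|\Gamma_n|\le4^{-n}$ and $|\Gamma_n'|\le1$. We choose it so that the closure $Z_n$ of $\{x\in B_3:|\Gamma_n'(\xi_\pm\cdot x)|<1\}$ has measure less than $2^{-n}$. Let $\chi$ be given by Lemma \ref{lem:field}, and put
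\[
W_1=-F_0[w_0]+5\delta(2\chi-1).
\]
To make $W_1$ stationary, we translate $w_0$, $g_\pm$ and $\psi_\pm$ by an independent uniform point of $\T$. We suppress this translation in the notation. With $W_*=-\lambda+4\eta$,
\begin{equation}\label{range}
W_*-\beta\le W_1\le W_*\le-\lambda/2\le-2\delta.
\end{equation}

For $n$ and $y_n$ as in Lemma \ref{lem:field}(ii), let $\zeta(x)=\xi_\pm\cdot(x-y_n)/R_n$ and $\tau(x)=\sqrt\delta\,\Gamma_n'(\zeta(x))$. Define
\[
w=w_0+\sqrt\delta\,R_n\Gamma_n(\zeta)+\tau g_\pm+\tau^2\psi_\pm.
\]
If $R_n$ is large enough, the first two derivatives of $\tau$ are as small as we wish. Then $F_0[w](x)$ is within $\delta$ of the left-hand side of \eqref{taylor} with $\tau$ frozen at the value $\tau(x)$. At each point of $B_{R_n}$, either $2\chi-1=\pm1$ or $\tau^2=\delta$. In both cases,
\begin{equation}\label{barrier}
\pm(F_0[w]+W_1)\ge2\delta\qquad\text{in }B_{R_n}.
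\end{equation}
Moreover, for some $M$ that does not depend on $n$,
\begin{equation}\label{barrier2}
|Dw|\le M,\qquad|w-\theta\cdot x|\le M(1+R_n4^{-n})\qquad\text{on }\R^d.
\end{equation}

\subsection{Hills and valleys}

Let $a_+=2\beta/\lambda$ and $a_-=-1$. For each $k\ge1$, choose a bounded smooth function $\Theta_k\le0$ on $\R$ such that
\[
0\le\Theta_k'\le1,\qquad\Theta_k'=1\text{ on }[-M(k+1),M(k+1)],\qquad|\Theta_k''|\le\eta_1.
\]
Choose also a smooth $\varphi_k$ with values in $[0,1]$, equal to $1$ on $B_{k+1}$ and supported in $B_{N_k}$. We take the radii $N_k$ increasing and so large that
\[
(1+\|\Theta_k\|_\infty)\big(|D\varphi_k|+|\Delta\varphi_k|\big)\le\eta_1.
\]
The small constant $\eta_1$ is fixed below.

Take an independent marked Poisson process in which the points with mark $k$ have intensity $2^{-k}N_k^{-d}$. Retain a point $(y,k)$ if $B(y,N_k)$ meets no ball $B(y',N_{k'})$ of another point with $k'\ge k$. The expected number of such competitors is finite. So retained points of every mark have positive intensity, and their balls $B(y,N_k)$ are pairwise disjoint.

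Let $W=W_1$ outside the balls $B(y,k+1)$ around the retained points. On $B(y,k)$, let $W=W_*$ if $k$ is even and $W=W_*-\beta$ if $k$ is odd. In the shells, interpolate with a smooth cutoff. Then $V=(W-W_*+\beta)/\beta$ is smooth and uniformly Lipschitz, takes values in $[0,1]$, and satisfies \eqref{hv}. It is a factor of the product of an ergodic action and a mixing action, so it is ergodic.

We now adapt the barriers, keeping the sign attached to $n$. Summing over the retained points, set
\[
\tilde w(x)=w(x)+a_\pm\sum_{(y,k)}\varphi_k(x-y)\,\Theta_k\big(w(x)-w(y)\big).
\]
At most one term is nonzero at each $x$. Let $s(x)=1+a_\pm\varphi_k\Theta_k'$ for that term, and let $s=1$ if there is none. The chain rule gives
\[
D\tilde w=s\,Dw+O(\eta_1),\qquad\Delta\tilde w=s\,\Delta w+O(\eta_1),
\]
uniformly in $k$ and $n$. For $s\ge0$ we have $G(sp)=sG(p)+\frac12s(s-1)|p|^2$. So we can fix $\eta_1$ such that
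\begin{equation}\label{rescale}
\Big|F_0[\tilde w]-sF_0[w]-\tfrac12s(s-1)|Dw|^2\Big|\le\delta.
\end{equation}
By \eqref{barrier2}, $s=1+a_\pm$ on the balls $B(y,k+1)$. These balls contain the set where $W\ne W_1$. We distinguish the two signs, working in $B_{R_n}$.

\emph{The sign $+$.} Here $s\ge1$, and $F_0[w]\ge\lambda/2$ by \eqref{range} and \eqref{barrier}. So \eqref{rescale} gives
\[
F_0[\tilde w]\ge F_0[w]+(s-1)\lambda/2-\delta.
\]
Where $W\ne W_1$, we have $(s-1)\lambda/2=\beta\ge W_1-W$. Hence $F_0[\tilde w]+W\ge\delta$.

\emph{The sign $-$.} Here $0\le s\le1$, and $F_0[w]\le-2\delta-W_1$, where the right-hand side is nonnegative. So \eqref{rescale} gives
\[
F_0[\tilde w]\le s(-2\delta-W_1)+\delta.
\]
Where $W\ne W_1$, we have $s=0$ and $W\le-2\delta$. Hence $F_0[\tilde w]+W\le-\delta$.

\begin{proof}[Proof of Theorem \ref{thm:control}(b)]
The functions $\tilde w$ are Lipschitz uniformly in $n$, and $\pm(\tilde w-w)\le0$. The quantity $|\tilde w(0)-w(0)|$ is bounded by a finite random variable $Y$ that does not depend on $n$, since at most one retained ball covers the origin. We apply Lemma \ref{lem:local} to $\tilde w$, in the medium with potential $W$. We take $z=0$, $K=n$, $t=R_n/n$ and $E=2M(1+R_n4^{-n})+Y$, where we may assume that $R_n\ge n^2$. Along the odd and the even indices of Lemma \ref{lem:field}(ii), we obtain
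\[
\HU(\theta)\ge\delta\qquad\text{and}\qquad\HL(\theta)\le-\delta.
\]
Replacing $W$ by $\beta V$ adds the same constant to both quantities.
\end{proof}

\appendix

\section{Laminations}

We include the proof of the following standard lemma for completeness.

\begin{lemma}\label{lem:lam}
Let $q=\sum_{i=1}^n\pi_iq_i$ be a convex combination of distinct points with positive weights. Let $O$ be bounded and open, and let $\eta>0$. There are $\psi\in C_c^\infty(O)$ and disjoint open sets $O_i\subset O$ such that $|\psi|\le\eta$, $|O_i|\ge(\pi_i-\eta)|O|$, and $q+D\psi=q_i$ on $O_i$. Moreover, $q+D\psi$ is everywhere within $\eta$ of $\conv\{q_1,\dots,q_n\}$.
\end{lemma}

\begin{proof}
Let $n=2$. Choose a smooth $1$-periodic $f$ with $-\pi_1\le f'\le\pi_2$, such that $f'=\pi_2$ on an interval of length close to $\pi_1$ and $f'=-\pi_1$ on an interval of length close to $\pi_2$. Choose $\varphi\in C_c^\infty(O)$ with values in $[0,1]$, equal to $1$ on an open set of nearly full measure. Then $\psi(x)=k^{-1}\varphi(x)f(k(q_1-q_2)\cdot x)$ has the required properties for large $k$.

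For $n>2$, first split $q$ into $q_1$ and the barycenter of the other points. Then apply the induction hypothesis in the open set that corresponds to this barycenter.
\end{proof}

\section{Bending the gradient with a small potential}\label{app:lens}

\begin{proof}[Proof of Lemma \ref{lem:lens}]
Since $\vartheta>2c$, the set $\{G<\lambda\}$ is the disc $B_\vartheta$. For $a\in[0,\vartheta]$, let $f_a$ solve
\[
\tfrac12f_a'+G(a,f_a)=\lambda,\qquad f_a(0)=0.
\]
Then $f_a$ is odd and nondecreasing, with limits $\pm\sqrt{\vartheta^2-a^2}$ at $\pm\infty$. It is smooth for $a>0$, and $f_\vartheta=0$. The map $a\mapsto f_a$ is continuous for locally uniform convergence. By monotonicity and the continuity of the limits, it is continuous in the supremum norm on $\R$. By the equation, so is $a\mapsto f_a'$.

For large $n$, put $a_j=j\vartheta/n$ and
\[
\phi_0(x)=\int_0^{x_2}f_{a_1},\qquad\phi_j(x)=a_jx_1+\int_0^{x_2}f_{a_j}\quad(1\le j\le n).
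\]
Then $F_0[\phi_j]=\lambda$ for $j\ge1$, and $\phi_n=\vartheta x_1$. The first and second derivatives of $\phi_{j+1}-\phi_j$ are bounded, uniformly in $j$, by some $\ep_n$ that tends to zero. In particular, $|\phi_{j+1}-\phi_j|\le\ep_n|x|$.

Let $\varphi$ be a smooth radial function with values in $[0,1]$, equal to $0$ on $B_1$ and to $1$ outside $B_2$. Define
\[
\phi(x)=\phi_0(x)+\sum_{j=0}^{n-1}\varphi(2^{-j}x)\big(\phi_{j+1}(x)-\phi_j(x)\big),\qquad R=2^n+1.
\]
This function is even in $x_2$ and equals $\vartheta x_1$ outside $B_{R-1}$. It equals $\phi_0$ in $B_1$, which gives the upper bound in \eqref{lensgrad}. On the annulus $2^j\le|x|\le2^{j+1}$ it equals $\phi_j+\varphi(2^{-j}x)(\phi_{j+1}-\phi_j)$. Hence, for every $x$, there is $a\in\{a_1,\dots,a_n\}$ such that
\begin{equation}\label{glue}
\big|D\phi(x)-(a,f_a(x_2))\big|+\big|D^2\phi(x)-\operatorname{diag}(0,f_a'(x_2))\big|\le C\ep_n,
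\end{equation}
with $C$ independent of $n$. So $|F_0[\phi]-\lambda|\le C\ep_n$, which is at most $\eta$ for large $n$.

It remains to prove the lower bound in \eqref{lensgrad}. Note that $G\le0$ on $\overline B_{2c}$. Suppose that $D\phi(x)=0$. By \eqref{glue}, $a+|f_a(x_2)|\le C\ep_n$. Since $f_a'\ge2\lambda$ as long as $|(a,f_a)|\le2c$, it follows that $|x_2|\le C\ep_n$. As $|D^2\phi|\le C$, we have $|D\phi|\le2c$ on the vertical segment from $x$ to the axis $\{x_2=0\}$. On this segment,
\[
\partial_{22}\phi=2F_0[\phi]-2G(D\phi)-\partial_{11}\phi\ge2\lambda-C\ep_n>0.
\]
But $\partial_2\phi$ vanishes at both ends of the segment, so $x_2=0$. Thus every critical point of $\phi$ lies on the axis and has $\partial_{22}\phi>0$. Near such a point, $|\partial_2\phi|$ is at least a positive multiple of $|x_2|$. Away from the critical points, $|D\phi|$ is locally bounded below. The compactness of $\overline B_R$ completes the proof.
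\end{proof}

\end{document}
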